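# The Manin–Peyre conjecture for split spherical varieties over $\mathbb Q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant and with equidistribution, for every smooth projective split spherical variety over $\mathbb Q$. There is no restriction on the dimension, the rank or the generic stabilizer, and the exceptional thin set is explicit. We first count points on average over a maximal unipotent subgroup, and then remove the average by measure rigidity.

## 1. Introduction

Hassett and Tschinkel [HT] explained the exponent in a count of Duke, Rudnick and Sarnak by computing the effective cone of a compactified $\mathrm{SL}_2$-orbit. The program behind their paper is to show in general that the effective cone governs the number of points of bounded height on compactifications of homogeneous spaces. For rational points, its sharp form is the Manin–Peyre conjecture [FMT, Pe]. We prove this conjecture for split spherical varieties.

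Let $G$ be a split connected reductive group over $\mathbb Q$, with Borel subgroup $B=TU$. Let $X$ be a smooth projective geometrically integral $G$-variety over $\mathbb Q$ of positive dimension. We call $X$ *split spherical* if $B$ has a dense orbit and every $B$-stable prime divisor of $X_{\overline{\mathbb Q}}$ is defined over $\mathbb Q$. Write $X^\circ$ for the open $G$-orbit and $\rho$ for the rank of $\operatorname{Pic}X$.

An adelic metric on $K_X$ defines the anticanonical height $H(x)=\prod_v\|\varpi(x)\|_v$ and local measures $\tau_v=|\varpi|_v/\|\varpi\|_v$, where $\varpi$ is a local generator of $K_X$. Peyre's measure on $X(\mathbb A)$ and his cone constant are
$$
\tau=\tau_\infty\prod_p(1-1/p)^\rho\,\tau_p,\qquad
\alpha_X=\frac1{(\rho-1)!}\int_{\Lambda_{\rm eff}(X)^\vee}e^{\langle K_X,y\rangle}\,dy .
$$
There is no Brauer factor, because $X$ is rational.

**Theorem 1.** *Let $X$ be a smooth projective split spherical variety over $\mathbb Q$, and let $\mathcal T\subset X^\circ(\mathbb Q)$ be the thin set of §2.3. For every adelic metric and every continuous function $f$ on $X(\mathbb A)$,*
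$$
\sum_{\substack{x\in X^\circ(\mathbb Q)\setminus\mathcal T\\ H(x)\le R}}f(x)
=\Big(\alpha_X\int_{X(\mathbb A)}f\,d\tau+o(1)\Big)R(\log R)^{\rho-1}\qquad(R\to\infty).
$$
*The set $\mathcal T$ comes from finitely many étale double covers of $X^\circ$. It is empty if the generic stabilizer is connected.*

**Previous results.** Among spherical varieties, the conjecture was known for the following classes:

- flag varieties [FMT], toric varieties [BT], and toric bundles over flag varieties [ST];
- wonderful compactifications of adjoint groups [STT, GMO];
- certain other wonderful varieties, under restrictive hypotheses on the stabilizer [GO].

Blomer, Brüdern, Derenthal and Gagliardi [BBDG1, BBDG2] began a program for split smooth spherical Fano varieties over $\mathbb Q$. They settled the threefolds and some higher-dimensional cases in which $G$ has semisimple rank one. Their work, and Le Rudulier's on Hilbert schemes of two points [LR], shows that a thin set must sometimes be removed.

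Theorem 1 completes that program, in all dimensions and ranks and without the Fano hypothesis. It applies, for example, to complete quadrics in any dimension, to all split wonderful varieties, and to all smooth projective bi-equivariant compactifications of split reductive groups. For general rational varieties with big anticanonical class, even the thin-set conjecture is false [LT]. We do not treat other number fields, non-split forms or other polarizations, and we give no explicit error term.

**Method.** In §§4–5 we evaluate the average of the counting measure over $U(\mathbb A)/U(\mathbb Q)$, which is the analogue of the constant term of an Eisenstein series. The effective cone and Peyre's constant appear at this stage. Quadratic symbols also appear. We control them by Heath-Brown's method of linked variables [HB] and a geometric lemma.

In §§6–7 we show that any limit of the counting measures is invariant under the adelic points of most simple factors of $G$. This uses Ratner's theorem, as do [EMS, GO], together with a recurrence argument in the style of Mozes [Mo]. The remaining factors are copies of $\mathrm{SL}_2$. They are treated in §8, using Kloosterman fractions and an idea of Hooley [Ho].

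## 2. Geometry

Passing to a central cover, we assume that $G=G'\times Z$, with $G'$ semisimple and simply connected and $Z$ a split torus.

### 2.1. The open $B$-orbit

We use the local structure theorem [BLV]; see [Ti], and [Sa, §2] for non-closed fields. It gives a parabolic $P\supset B$ with unipotent radical $U_P$, a quotient torus $A$ of $T$, and an isomorphism over $\mathbb Q$
$$X_B\simeq U_P\times A,$$
where $X_B$ is the open $B$-orbit. The projection $\pi:X_B\to A$ is $T$-equivariant, and its fibres $X_a$ are the $U$-orbits. Near the generic point of a $G$-stable prime divisor, the isomorphism extends with $A$ replaced by a toric embedding of $A$.

Let $D_i$, $i\in I$, be the $B$-stable prime divisors, and put $n=|I|$. Their union is $X\setminus X_B$, and they generate $\operatorname{Pic}X$ and the effective cone. Those that meet $X^\circ$ are called *colours*.

Let $\Lambda$ be the character lattice of $A$. The valuation $\operatorname{ord}_{D_i}$ defines a cocharacter $\lambda_i\in\Lambda^\vee$. Since $\operatorname{Pic}X=\mathbb Z^I/\Lambda$ is torsion-free, there is an exact sequence
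$$
0\to(\operatorname{Pic}X)^\vee\to\mathbb Z^I\xrightarrow{\ \mathbf e_i\mapsto\lambda_i\ }\Lambda^\vee\to0. \tag{1}
$$
In particular $\dim A=n-\rho$. The dual of the effective cone is
$$C_I=\{\ell\in\mathbb R_{\ge0}^I:\textstyle\sum\ell_i\lambda_i=0\}.$$
It has dimension $\rho$. It contains a vector with all coordinates positive, namely the class of a complete intersection curve.

Let $\omega=du\wedge\omega_A$ be the product of the standard invariant forms on $U_P$ and $A$. It is $U$-invariant. Its inverse is a wedge of vector fields from $\operatorname{Lie}B$, and these are tangent to every $D_i$. Hence
$$\operatorname{div}\omega=-\sum\kappa_iD_i,\qquad\kappa_i\ge1.$$

### 2.2. Simple roots

Let $\alpha$ be a simple root, $P_\alpha\supset B$ the corresponding minimal parabolic, and $X_\alpha=P_\alpha X_B$. The group $P_\alpha$ acts on $P_\alpha/B=\mathbb P^1$. We choose the coordinate so that $B$ fixes $\infty$.

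We say that $\alpha$ *moves* $D_i$ if $D_i$ is not $P_\alpha$-stable, or equivalently if $D_i$ meets $X_\alpha$. Every colour is moved by some simple root.

Suppose that $\alpha$ moves a colour. The stabilizer in $P_\alpha$ of a point $x\in X_\alpha$ has a dense orbit in $\mathbb P^1$, whose complement has one or two points. Recording these points gives a smooth equivariant surjection $X_\alpha\to Y_\alpha$ of one of three types.

| Type | $Y_\alpha$ | Colours moved | $\delta_\alpha$ | $\langle\alpha^\vee,\chi\rangle$ |
|---|---|---|---|---|
| U | points $z\in\mathbb P^1$ | $D:\ z=\infty$ | | $\operatorname{ord}_Df$ |
| T | ordered pairs $z_1\ne z_2$ | $D^+:\ z_1=\infty$ and $D^-:\ z_2=\infty$ | $z_1-z_2$ | $\operatorname{ord}_{D^+}f+\operatorname{ord}_{D^-}f$ |
| N | unordered pairs $z_1\ne z_2$ | $D:\ \infty\in\{z_1,z_2\}$ | $(z_1-z_2)^2$ | $2\operatorname{ord}_Df$ |

The last column states Luna's relations for a $B$-eigenfunction $f$ of weight $\chi$ [Lu, §1.4]. The function $\delta_\alpha$ is a constant times a character of $A$. Its weight is $-\alpha$ in type T and $-2\alpha$ in type N.

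In type N we also describe the pair as the roots of $y_0z^2+y_1z+y_2$. Then $D=\{y_0=0\}$ and
$$\delta_\alpha=(y_1^2-4y_0y_2)/y_0^2. \tag{2}$$

**Lemma 2.** *Let $Y$ be the quotient of $X_\alpha$ by the unipotent radical of $P_\alpha$.*

*(a) The map $Y\to Y_\alpha$ is a torsor under a subtorus $A_\alpha\subset A$, and $\pi$ is $A_\alpha$-equivariant. In type U, $A_\alpha=A$. In types T and N, $\delta_\alpha$ identifies $A/A_\alpha$ with $\mathbb G_m$, so its character is primitive in $\Lambda$.*

*(b) If $\alpha$ does not move $D_k$, then $z_1,z_2$ (in type T) and $\delta_\alpha$ (in types T and N) have no pole along $D_k$.*

*Proof.* (a) Write $Y=M/M_0$, where $M$ is the Levi quotient of $P_\alpha$.

In type U, $M_0$ lies between a Borel subgroup $B_M$ and its unipotent radical. We take the torus $B_M/M_0$, acting on the right.

In the other types we take $Z(M)M_0/M_0$. In type T this is connected, because $Z(M)M_0$ is a maximal torus. In type N, $Z(M)M_0$ is the normalizer of a maximal torus. So $[M_0,M_0]$ is a maximal torus of $[M,M]$, and contains the centre of $[M,M]$. Our group is then a quotient of $Z(M)^0$, and is again connected.

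The group $U$ acts by translations on the open $B$-orbit of $Y_\alpha$. The quotient is a point in type U, and is $\mathbb G_m$, via $\delta_\alpha$, otherwise. Dividing the torsor by these translations gives (a).

(b) The map to $\mathbb P^1\times\mathbb P^1$ or $\operatorname{Sym}^2\mathbb P^1$ extends to the generic point of $D_k$. The image of $D_k$ is $\mathrm{PGL}_2$-stable, so its general member is a pair not containing $\infty$. ∎

### 2.3. The thin set

Let $I_N\subset I$ index the colours moved by a root of type N. For $i\in I_N$ fix such a root $\alpha$, and put
$$\delta_i=\delta_\alpha,\qquad n_{ik}=\operatorname{ord}_{D_k}\delta_i.$$
Then $n_{ii}=-2$, and $n_{ik}\ge0$ for $k\ne i$. By (1) and primitivity, $n_{ik}$ is odd for some $k$.

Let $I_0$ be the set of $i\in I_N$ such that $n_{ik}$ is even for every colour $D_k$. For $i\in I_0$, adjoining $\sqrt{\delta_i}$ defines a geometrically connected étale double cover of $X^\circ$. **We define $\mathcal T$ to be the union of the images of the rational points of these covers.**

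The action of $G'$ lifts to each cover, because $G'$ is simply connected. The action of $Z$ lifts because $Z$ fixes $\delta_i$. So $\mathcal T$ is $G(\mathbb Q)$-invariant. The whole centre of $G$ fixes $\sqrt{\delta_i}$, which has weight $-\alpha$. Thus the cover is also homogeneous under the original group, and cannot exist if the generic stabilizer in that group is connected.

A point $x\in X_B(\mathbb Q)$ lies in $\mathcal T$ exactly when $\delta_i(x)$ is a square for some $i\in I_0$. This depends only on $a=\pi(x)$, and we then also write $a\in\mathcal T$.

### 2.4. Unlinked sets

Let $\hat I=I\sqcup\{i^*:i\in I_N\}$, and put $\lambda_{i^*}=\lambda_i$ and $\kappa_{i^*}=\kappa_i$. The following pairs, and no others, are called *linked*:

- $\{i^*,k\}$, for $k\in I$ with $n_{ik}$ odd;
- $\{i^*,k^*\}$, when $n_{ik}+n_{ki}$ is odd.

For $J\subset\hat I$ put $C_J=\{\ell\in\mathbb R_{\ge0}^J:\sum\ell_j\lambda_j=0\}$.

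**Lemma 3.** *Suppose that $J\ne I$ contains no linked pair, and no pair $\{i,i^*\}$ with $i\in I_0$. Then $\dim C_J<\rho$.*

*Proof.* Choose $\ell\in C_J$ with maximal support $J_1$, so that $C_J=C_{J_1}$. Let $\bar\ell\in C_I$ be its image under the map that forgets stars.

We first show that $J_1\to I$ is injective. Suppose that $i,i^*\in J_1$, and let $\alpha$ be the root of $i$. Since $i\notin I_0$, there is a colour $D_k$ with $n_{ik}$ odd. Let $\beta$ be a root moving it. By Luna's relations, $\beta$ has type T or N, and $\delta_i$ has odd order along every colour moved by $\beta$. These orders are positive, so $\langle\beta^\vee,\alpha\rangle<0$. Hence $\langle\alpha^\vee,\beta\rangle<0$, which gives $\operatorname{ord}_{D_i}\delta_\beta>0$.

Now $\sum_h\bar\ell_h\operatorname{ord}_{D_h}\delta_\beta=0$. By Lemma 2(b), some colour moved by $\beta$, which we may call $D_k$, has $\bar\ell_k>0$. Since $k$ is linked to $i^*$, we must have $k\in I_N$ and $k^*\in J_1$. Since $k^*$ is not linked to $i$, the integer $n_{ki}$ is even. But then $i^*$ and $k^*$ are linked, a contradiction.

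So $C_J$ is identified with a face of $C_I$. The face is proper unless $J_1\to I$ is bijective. Assume it is bijective, and put $I_1=\{i:i^*\in J_1\}$. If $I_1$ is empty then $J\supset I$. Every $i^*$ is linked to an element of $I$, so $J=I$, which is excluded. Thus $I_1\ne\emptyset$.

Define a matrix over $\mathbb F_2$ by $\Xi_{ik}=n_{ik}$ for $i\in I_1$, and $\Xi_{ik}=0$ otherwise. It is alternating because $J_1$ has no linked pair. Its rows factor through $\Lambda^\vee/2$. By (1) it descends to a nonzero alternating form $\sum_s\chi_s\wedge\chi_s'$ on $\Lambda^\vee/2$, with $\chi_s,\chi_s'\in\Lambda$.

Consider the sum of quaternion symbols $\sum_s(\chi_s,\chi_s')\in\operatorname{Br}\overline{\mathbb Q}(X)$. It is nonzero, because the symbols formed from pairs of coordinates of $A$ are independent, as iterated residues show. It is unramified on $X_B$.

Its residue along $D_k$ is the restriction of a character which, up to constants and squares, equals $\delta_k$ if $k\in I_1$ and $1$ otherwise. By (2), $\delta_k$ is a square in the completion of the function field at $D_k$. So all residues vanish. This contradicts $\operatorname{Br}X_{\overline{\mathbb Q}}=0$, which holds because $X$ is smooth, projective and rational. ∎

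## 3. Reformulation

Put $\mathcal X=X(\mathbb A)\times\mathbb R_{>0}$. For $g\in G(\mathbb A)$ and $x\in X(\mathbb A)$ let
$$c(g,x)=\prod_v\|\varpi_v\|_v/\|g_v^*\varpi_v\|_v,$$
where $\varpi_v$ is a nonzero element of the fibre of $K_X$ at $g_vx_v$. Almost all factors equal $1$. The formula $g(x,t)=(gx,c(g,x)t)$ defines a continuous action on $\mathcal X$. By change of variables it preserves
$$\mathfrak m=\alpha_X\,\tau\otimes dt.$$

For rational $g$ and $x$ we have $H(gx)=c(g,x)H(x)$. So, with $L=\log R$, the measure
$$
\nu_R=\frac1{RL^{\rho-1}}\sum_{x\in X^\circ(\mathbb Q)\setminus\mathcal T}\operatorname{Dirac}_{(x,H(x)/R)}
$$
is $G(\mathbb Q)$-invariant. We shall prove that
$$\nu_R\to\mathfrak m\quad\text{vaguely as }R\to\infty. \tag{3}$$

This gives the asymptotic formula in the range $R/2<H\le R$, and Theorem 1 follows by dyadic summation. Here we use that $X^\circ$ has finitely many rational points of bounded height. This holds on $X_B$ because all $\kappa_i$ are positive, so that a multiple of $-K_X$ is ample plus an effective divisor supported off $X_B$. It follows for $X^\circ$, which is covered by finitely many $G(\mathbb Q)$-translates of $X_B$.

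A change of metric transports both $\nu_R$ and $\mathfrak m$ by the same homeomorphism of $\mathcal X$. We may therefore assume that the metric is smooth. At finite places, "smooth" means locally constant.

Let $S$ be any sufficiently large finite set of places containing $\infty$ and $2$. We require that the constructions of §2 spread out over the ring $\mathbb Z_S$ of $S$-integers, and that the metric is the model metric outside $S$. Put $\mathbb Q_S=\prod_{v\in S}\mathbb Q_v$. On $X_B(\mathbb Q_v)$ put $H_v=\|\omega\|_v$, so that $\tau_v=H_v^{-1}|\omega|_v$.

## 4. Local densities

Let $p\notin S$. For $x\in X_B(\mathbb Q_p)\subset X(\mathbb Z_p)$, let $e(x)\in\mathbb Z_{\ge0}^I$ be the vector of intersection multiplicities with the $D_i$. Then
$$H_p(x)=p^{\kappa\cdot e(x)},\qquad \pi(x)\in A(\mathbb Z_p)\prod_i\lambda_i(p)^{e_i(x)}.$$
For $a$ in the coset belonging to $e$, define
$$w_p(e,a)=\int_{x\in X_a(\mathbb Q_p),\ e(x)=e}H_p(x)^{-1}\,du .$$

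Write $|e|=\sum e_i$. For $i\in I_N$ let $\chi_{i,p}(a)$ be the Legendre symbol $\big(\frac{p^2\delta_i(a)}p\big)$, and put $\chi_{i,p}=0$ for the other $i$. Define
$$
w_p^0(0,a)=1,\qquad w_p^0(\mathbf e_i,a)=\frac{1+\chi_{i,p}(a)}p,\qquad w_p^0(e,a)=0\quad(|e|\ge2),
$$
and put $\varepsilon_p=w_p-w_p^0$.

**Lemma 4.** *We have $\varepsilon_p(0,\cdot)=0$. Each $\varepsilon_p(e,\cdot)$ is invariant under the kernel of $A(\mathbb Z_p)\to A(\mathbb F_p)$. For some $\eta>0$ independent of $p$,*
$$\sum_ep^{\eta|e|}\sup_a|\varepsilon_p(e,a)|\ll p^{-3/2}.$$

*Proof.* The first claim follows from $X_B(\mathbb Z_p)=U_P(\mathbb Z_p)\times A(\mathbb Z_p)$.

The function $w_p(e,\cdot)$ is invariant under the image of $T(\mathbb Z_p)$ in $A(\mathbb Z_p)$. This image contains the kernel of reduction and has bounded index. This proves the second claim, and also gives
$$\sup_aw_p(e,a)\ll\tau_p\{e(x)=e\}.$$

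The divisor $\sum D_i$ is smooth outside a subset of codimension two in $X$, so $\tau_p\{|e(x)|\ge2\}\ll p^{-2}$. A log resolution with good reduction outside $S$ gives $\tau_p\{|e(x)|\ge k\}\ll p^{-ck}$ for some $c>0$. These two bounds dispose of the terms with $|e|\ge2$.

It remains to show that $\varepsilon_p(\mathbf e_i,\cdot)\ll p^{-2}$. By the same invariance, points reducing into a fixed $B$-stable closed subset of codimension at least two contribute $O(p^{-2})$. If $D_i$ is $G$-stable, the other points contribute $1/p$, by the toric description in §2.1.

If $\alpha$ moves $D_i$, we may restrict to $X_\alpha(\mathbb Z_p)$. The map $X_\alpha\to Y$ is smooth, and its fibres are affine spaces. So it sends $\tau_p$ to the canonical measure on $Y(\mathbb Z_p)$, which is $A_\alpha(\mathbb Z_p)$-invariant. By Lemma 2(a) we can compute on $Y_\alpha(\mathbb Z_p)$. There the condition $e=\mathbf e_i$ defines a set of measure $p^{-1}(1-p^{-1})$.

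- In type U there is nothing more to prove.
- In type T the set is, up to symmetry, $\{z_1\in p^{-1}\mathbb Z_p^\times,\ z_2\in\mathbb Z_p\}$. On it $\delta_\alpha$ is uniformly distributed in $p^{-1}\mathbb Z_p^\times$.
- In type N the set is $\{y_0\in p\mathbb Z_p^\times,\ y_1=1,\ y_2\in\mathbb Z_p\}$. By (2), $\delta_\alpha$ is uniformly distributed in $p^{-2}\mathbb Z_p^{\times2}$. ∎

## 5. The unipotent average

### 5.1. A sum over the torus

For a vector $d=(d_i)_{i\in I}$ of positive integers prime to $S$, put
$$\lambda(d)=\prod_i\lambda_i(d_i),\qquad w(d,a)=\prod_{p\notin S}w_p(\operatorname{ord}_pd,a).$$
For $W\in C_c^\infty(A(\mathbb Q_S)\times\mathbb R)$, $\theta\in C^\infty(\mathbb R^I)$ and $b\in A(\mathbb Q_S)$, define
$$
\Sigma(W,\theta;b,L)=\sum_d\ \sum_{\substack{a\in A(\mathbb Z_S)\lambda(d)\\ a\notin\mathcal T}}
w(d,a)\,W(a/b,\ \kappa\cdot\log d-L)\,\theta\Big(\frac{\log d}L\Big).
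$$
In coordinates on $A$, put $\|b\|=\sum_{v\in S}\sum_j\big|\log|b_j|_v\big|$.

Let $\mathcal P=\{\ell\in C_I:\kappa\cdot\ell=1\}$. Define a measure $\sigma$ on $\mathcal P$ by writing Lebesgue measure on $C_I$ as $h^{\rho-1}dh\,d\sigma$, where $h=\kappa\cdot\ell$. Then $\sigma(\mathcal P)=\alpha_X$. Finally put
$$c_S=\prod_{p\in S}(1-1/p)^\rho\prod_{p\notin S}(1-1/p)^\rho\,\tau_p(X(\mathbb Q_p)).$$

**Proposition 5.** *As $L\to\infty$, uniformly for $\|b\|\le(\log L)^2$,*
$$
\Sigma(W,\theta;b,L)=L^{\rho-1}\Big(c_S\int W\,|\omega_A|\,dh\int_{\mathcal P}\theta\,d\sigma+o(1)\Big).
$$
*Also $\Sigma(W,1;b,L)\ll(2+|L|)^{2n}$ for all $b$ and all real $L$.*

We use two estimates. In both, $m\sim M$ means $M\le m<2M$.

**(E1)** [HB, Lemma 4]. For coefficients bounded by $1$ and supported on odd squarefree integers,
$$\sum_{m\sim M,\ m'\sim M'}x_my_{m'}\Big(\frac m{m'}\Big)\ll MM'\min(M,M')^{-1/32}.$$

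**(E2)** Let $\mathcal B$ be a product of $k$ intervals contained in $\prod[M_j,2M_j)$. Fix reduced residue classes modulo $q$ for the $m_j$. The number of $m\in\mathcal B$ in these classes with $\prod m_j$ squarefree is
$$
\frac{\operatorname{vol}\mathcal B}{q^k}\prod_{p\nmid q}\Big(1-\frac1p\Big)^k\Big(1+\frac kp\Big)+O_k\Big((\min M_j)^{-1/4}\prod M_j\Big).
$$

To prove (E2), write $\mu^2(\prod m_j)=\sum_{l_j\mid m_j}c(l)$. The local generating polynomial of $c$ is $(1+\sum t_j)\prod(1-t_j)$. It has no linear terms, so $\sum|c(l)|\prod l_j^{-3/4}<\infty$. Now count the multiples of $l_j$ in the given interval and class, with error $O(\min(1,M_j/l_j))=O((M_j/l_j)^{3/4})$.

*Proof of Proposition 5.* **Step 1: expansion.** At each prime dividing $d$, split $w_p$ into the terms $\varepsilon_p$, $1/p$ and $\chi_{i,p}/p$. This writes
$$d_i=g_im_im_{i^*},\qquad a=s\lambda(d),\quad s\in A(\mathbb Z_S),$$
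where $m_{i^*}$ is omitted if $i\notin I_N$. The product $\prod_{j\in\hat I}m_j$ is squarefree, and is prime to $S$ and to $|g|:=\prod g_i$. The weight $w(d,a)$ is replaced by
$$
\varepsilon(g,a)\prod_{j\in\hat I}\frac1{m_j}\prod_{i\in I_N}\Big(\frac{m_{i^*}^2\delta_i(a)}{m_{i^*}}\Big),
\qquad\varepsilon(g,a)=\prod_{p\,\mid\,|g|}\varepsilon_p(\operatorname{ord}_pg,a). \tag{4}
$$

By Lemma 4, $\sum_g|g|^\eta\sup_a|\varepsilon(g,a)|<\infty$. The support of $W$ leaves $O(1)$ choices for $s$, all with $\|s\|\ll1+\|b\|$. It also forces $m_j\ll e^L$. This proves the bound $(2+|L|)^{2n}$. It also allows us to assume $|g|\le L^C$, for a large constant $C$, with error $o(1)$.

Fix $g$ and $s$. Put $q=q_0|g|$, where $q_0$ is a large fixed power of the product of the primes in $S$. Then $\varepsilon(g,a)$ depends only on $m\bmod q$. The same holds for the dependence of $W$ on the finite components of $a$.

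**Step 2: boxes.** Divide the sum into $O(L^{2n})$ boxes $m_j\sim M_j$, with each $M_j$ a power of $2$. Put $Q_k=\exp((\log L)^k)$. For each box choose $k\in\{2,\dots,2n+2\}$ such that no $M_j$ lies in $[Q_k,Q_{k+1})$.

Call the variables indexed by $J=\{j:M_j\ge Q_{k+1}\}$ *large*, and the others *small*. Fix the small variables and put
$$q'=q\prod_{j\notin J}m_j\le Q_k^{O(1)}.$$
An error $Q_k^{O(1)}Q_{k+1}^{-1/32}$ per box is smaller than any power of $L^{-1}$, so we ignore such errors. Smooth weights are removed by partial summation. Their derivatives in the variables $\log m_j$ are bounded uniformly in $b$.

The condition $a\notin\mathcal T$ does not depend on the values of the large variables. Indeed, $\delta_i(a)$ is never a square if a large variable occurs in it to an odd power.

By quadratic reciprocity, the product of symbols in (4) is a function of the large variables modulo $q'$, times one Jacobi symbol for each linked pair in $J$. There are four cases.

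*(i) $J$ contains a linked pair.* Fix the other variables, split into classes modulo $q'$, and apply (E1). The box is negligible.

In the remaining cases the summand is a smooth weight times a function that is periodic modulo $q'$. By (E2), we may replace that function by its mean over reduced classes.

*(ii) $J$ has no linked pair, and contains $\{i,i^*\}$ with $i\in I_0$.* If $n_{ih}$ is odd, then $D_h$ is $G$-stable, so $d_h=g_hm_h$. Moreover $m_h$ is small, since $h$ is linked to $i^*$. So the squarefree integer $\Delta$ representing $\delta_i(a)$ modulo squares is fixed, and $4\Delta\mid q'$. Since $a\notin\mathcal T$, we have $\Delta\ne1$.

The $i$-th symbol in (4) is $(\Delta/m_{i^*})$. All other periodic factors depend on $m_i,m_{i^*}$ only through $m_im_{i^*}\bmod q'$. For the $h$-th symbol this holds because $m_{h^*}$ is small whenever $n_{hi}$ is odd. So the substitution of classes $(m_i,m_{i^*})\mapsto(u^{-1}m_i,um_{i^*})$ multiplies the periodic function by the nontrivial character $(\Delta/u)$. Its mean is therefore zero.

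*(iii) $J\ne I$, and neither (i) nor (ii) holds.* In a contributing box, $\ell=(\log M_j)_{j\in J}$ satisfies $\sum\ell_j\lambda_j=0$ and $\sum\kappa_j\ell_j=L$ up to errors $(\log L)^{O(1)}$. An approximate solution of a fixed homogeneous system of linear inequalities lies within a constant times the error of an exact solution. So $\ell$ lies within $(\log L)^{O(1)}$ of $C_J$.

By Lemma 3 there are $O(L^{\rho-2}(\log L)^{O(1)})$ such boxes. Each contributes $O(\sup|\varepsilon(g,\cdot)|)$. The total is $o(L^{\rho-1})$.

*(iv) $J=I$.* By (1), the homomorphism
$$\lambda:((\mathbb Z/q')^\times)^I\to A(\mathbb Z/q')$$
is surjective. So the mean over reduced classes is a mean over cosets of $A(\mathbb Z_p)$, for $p\mid q'$. If $p\mid m_{i^*}$, the mean of $\chi_{i,p}$ is zero, because $\delta_i$ is primitive. Only the terms with all $m_{i^*}=1$ remain.

**Step 3: the main term.** For these terms, (E2) gives the density
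$$\prod_p(1-1/p)^n\big(1+1_{p\nmid q}\,n/p\big),$$
multiplied by the means just described, and by an integral over $\ell=(\log m_i)_{i\in I}$. The region of integration lies in $\mathbb R_{\ge0}^I$. It contains every point whose coordinates all exceed a fixed power of $\log L$.

By (1), $d\ell$ is the product of $|\omega_A|$ on $A(\mathbb R)^0$ and the lattice-normalized measure on $(\operatorname{Pic}X)^\vee_{\mathbb R}$. Fix the two arguments of $W$ in its support. The remaining $\rho-1$ coordinates range over $L\mathcal P$, up to displacements of size $(\log L)^{O(1)}$. Their integral is $L^{\rho-1}(\int_{\mathcal P}\theta\,d\sigma+o(1))$.

Now sum over $g$ and $s$; the sum over $g$ converges absolutely. Recall that $A(\mathbb Z_p)$ has volume $(1-1/p)^{n-\rho}$. With bars denoting means over cosets, the factor at $p\notin S$ is
$$
(1-1/p)^n\Big(1+\frac np+\sum_e\bar\varepsilon_p(e)\Big)=(1-1/p)^n\sum_e\bar w_p(e)=(1-1/p)^\rho\,\tau_p(X(\mathbb Q_p)).
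$$
The elements $s$ represent the cosets of $A(\mathbb R)^0\prod_{p\in S}A(\mathbb Z_p)$ in $A(\mathbb Q_S)$. So the places in $S$ give $\prod_{p\in S}(1-1/p)^\rho\int W|\omega_A|\,dh$. ∎

### 5.2. Convergence of the averaged measures

Let $\nu_R^B$ be the part of $\nu_R$ coming from $X_B(\mathbb Q)$. Give $[U]=U(\mathbb A)/U(\mathbb Q)$ its invariant probability measure. For a $U(\mathbb Q)$-invariant measure $\nu$ on $\mathcal X$, put $\bar\nu=\int_{[U]}u\nu\,du$.

**Proposition 6.** *The measures $\overline{\nu_R^B}$ converge vaguely to $\mathfrak m$.*

*Proof.* Consider test functions
$$\Phi(x,t)=\Phi_S(x_S)\,t^{-1}\phi(\log t),\qquad\Phi_S\in C_c^\infty(X_B(\mathbb Q_S)),\quad\phi\in C_c^\infty(\mathbb R). \tag{5}$$
The normal subgroup $U_P$ of $U$ acts simply transitively on each $X_a$. So averaging turns the sum over $X_a(\mathbb Q)$ into an integral over $X_a(\mathbb A)$. With $H_S=\prod_{v\in S}H_v$, we get
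$$
\overline{\nu_R^B}(\Phi)=L^{1-\rho}\Sigma(W,1;1,L),\qquad
W(a,h)=\int_{X_a(\mathbb Q_S)}\Phi_S\,H_S^{-1}\phi(h+\log H_S)\,du.
$$
By Proposition 5 this tends to $\mathfrak m(\Phi)$. As $S$ can be enlarged, it remains to show that no mass escapes to the boundary of $X_B(\mathbb Q_S)$.

For $k\ge1$ let $E_k\subset X_B(\mathbb Q_S)$ be the set where $k\le\log H_S<k+1$. Since all $\kappa_i\ge1$, the function $H_S$ is proper, and $\|\pi(x)\|\ll k$ on $E_k$. A small positive power of $H_S$ is integrable for $\tau_S=\prod_{v\in S}\tau_v$. So $\tau_S(E_k)\ll e^{-ck}$ for some $c>0$.

A compact neighbourhood of $1$ in $T(\mathbb Q_S)$ changes $H_S$ and $du$ by bounded factors. Its image is a neighbourhood of $1$ in $A(\mathbb Q_S)$. Therefore
$$\sup_a\int_{X_a\cap E_k}H_S^{-1}du\ll e^{-ck}.$$

Restrict $t$ to a compact interval. The mass of $\{x_S\in E_k\}$ is then
$$\ll L^{1-\rho}e^{-ck}\sum_b\Sigma(W_0,1;b,L-k),$$
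for a fixed $W_0\ge0$ and $O(k^{O(1)})$ elements $b$ with $\|b\|\ll k$. Use the asymptotic formula of Proposition 5 for $k\le(\log L)^{3/2}$, and its crude bound otherwise. The total over $k\ge k_0$ is $O(e^{-ck_0/2})+o(1)$. ∎

## 6. Limit measures

Choose a compact set $\Omega=\Omega_\infty\times U(\hat{\mathbb Z})$ that surjects onto $[U]$. For a $U(\mathbb Q)$-invariant measure $\nu$ and compact $C\subset\mathcal X$,
$$\nu(C)\le\bar\nu(\Omega C). \tag{6}$$
By Proposition 6, the measures $\nu_R^B$ are therefore locally bounded as $R\to\infty$.

**Lemma 7.** *The difference $\nu_R-\nu_R^B$ tends vaguely to $0$.*

*Proof.* Call a set of rational points *negligible* if its contribution to $\nu_R$ tends vaguely to $0$. This notion is $G(\mathbb Q)$-invariant.

Let $\alpha$ move a colour, and let $c\in\mathbb Q$. According to the type, let $E\subset X$ be the closure of $\{z=c\}$, of $\{z_j=c\}$ for one $j\in\{1,2\}$, or of $\{c\in\{z_1,z_2\}\}$.

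For almost all $p$, the set $U(\mathbb Z_p)E(\mathbb Z_p)$ misses a subset of $X_\alpha(\mathbb Z_p)$ of measure $\gg1/p$. In the three types, it misses the points whose reduction has $z=\infty$, has $z_j=\infty$, or is a pair of conjugate points not defined over $\mathbb F_p$.

Since $\sum1/p=\infty$, the set $\Omega E(\mathbb A)$ is $\tau$-null. By (6) and Proposition 6, $(E\cap X_B)(\mathbb Q)$ is negligible.

Choose two elements of $P_\alpha(\mathbb Q)$ sending $0$ and $1$, respectively, to $\infty$. Every rational point of $X_\alpha\setminus X_B$ is carried by one of them into one of finitely many sets $E\cap X_B$. So $X_\alpha\setminus X_B$ is negligible.

It follows that $\gamma X_B$ and $X_B$ differ by a negligible set for $\gamma\in P_\alpha(\mathbb Q)$. These groups and $B(\mathbb Q)$ generate $G(\mathbb Q)$, so the same holds for every $\gamma\in G(\mathbb Q)$. Finitely many translates $\gamma X_B$ cover $X^\circ$. ∎

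From now on, $\nu$ is a vague limit of $\nu_R$ along a sequence $R\to\infty$. To prove (3) it suffices to show that $\nu=\mathfrak m$. We know that
$$\nu\text{ is }G(\mathbb Q)\text{-invariant},\qquad\bar\nu=\mathfrak m. \tag{7}$$
In particular, every $U(\mathbb A)$-invariant $\mathfrak m$-null Borel set is $\nu$-null. We need three more consequences of (7). Write $G_x$ for the stabilizer of $x$, and $\mathfrak g'=\operatorname{Lie}G'$.

**Lemma 8.**

*(a) For compact $C\subset\mathcal X$, we have $\sup_{g\in G(\mathbb A)}(g\nu)(C)<\infty$.*

*(b) For $\nu$-almost every $(x,t)$, all $x_v$ lie in $X^\circ$, and for some prime $p$ the group $G_{x_p}^0$ has a $\mathbb Q_p$-split maximal torus.*

*(c) Let $p$ be a prime, and let $\mathfrak l\subset\mathfrak g'$ be a $\mathbb Q$-subspace that is not an ideal. The set of $(x,t)$ such that $x_p\in X^\circ$ and $G_{x_p}^0$ normalizes $\mathfrak l$ is $\nu$-null.*

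*Proof.* (a) By reduction theory, $G(\mathbb A)=\Omega_1T^-\Omega_2G(\mathbb Q)$. Here $\Omega_1\subset G(\mathbb A)$ and $\Omega_2\subset U(\mathbb A)$ are compact, and $T^-\subset T(\mathbb R)$ is defined by $|\alpha|\le1$ for all simple roots $\alpha$. For $g\in\Omega_1T^-\Omega_2$, the sets $g\Omega g^{-1}$ lie in a fixed compact set $\Omega'$. By (6), (7) and the invariance of $\mathfrak m$,
$$\nu(g^{-1}C)\le\mathfrak m(\Omega g^{-1}C)=\mathfrak m(g\Omega g^{-1}C)\le\mathfrak m(\Omega'C).$$

(b) The condition is $G(\mathbb A)$-invariant, so it suffices to check it for $\mathfrak m$. The first part is clear. Fix $x_0\in X_B(\mathbb Q)$. A maximal torus of $G_{x_0}^0$ splits at infinitely many primes, and $\tau_p(B(\mathbb Z_p)x_0)\gg1$. Since $\tau$ is a product measure, almost every $x$ has $x_p\in B(\mathbb Z_p)x_0$ for one of these primes.

(c) The line $\bigwedge^{\dim\mathfrak l}\mathfrak l$ is not $G$-stable. So it projects onto a line $\mathfrak r$ in some nontrivial irreducible summand $V$ of $\bigwedge^{\dim\mathfrak l}\mathfrak g'$. As $G$ is split, $V$ is absolutely irreducible. The stabilizer $Q$ of $\mathfrak r$ is a proper $\mathbb Q$-subgroup containing the normalizer of $\mathfrak l$.

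The subgroup $G_{x_0}^0$ is spherical, so its eigenspaces in $V$ have dimension at most one [VK]. It therefore fixes only finitely many lines. If $G^0_{gx_0}\subset Q$, then $g^{-1}\mathfrak r$ is one of them. Hence the locus $\{x\in X^\circ:G_x^0\subset Q\}$ is geometrically a finite union of orbits $Qx_j$, with $G_{x_j}^0\subset Q$.

We claim that $U'Q$ is not dense in $G$ for some $U'=\gamma U\gamma^{-1}$ with $\gamma\in G(\mathbb Q)$.

- If $Q^0$ is not reductive, then $Q$ lies in a proper parabolic $\mathbb Q$-subgroup by the Borel–Tits theorem. Take $U'$ inside that parabolic.
- If $Q^0$ is reductive, then $G/Q$ is affine of positive dimension. Its coordinate ring contains a nonconstant highest weight vector. So $U$ has no dense orbit on it.

The preimage of $U'Qx_j$ in $G$ is $U'QG_{x_j}$, a finite union of translates of $U'Q$. Our locus therefore lies in a proper closed $U'$-stable subvariety. After translating by $\gamma^{-1}$, the set in (c) lies in a $U(\mathbb A)$-invariant $\mathfrak m$-null set. ∎

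## 7. Rigidity

Call a simple factor of $G'$ *toral* if the projection of $G_x^0$ to it is a torus, for $x\in X^\circ$. Let $G^+$ be the product of the other simple factors.

We use the following theorem of Ratner [Ra] and Margulis–Tomanov [MT], in the arithmetic form due to Tomanov [To, Theorem 2].

**Measure classification.** *Let $\mathsf G=G'(\mathbb R)\times G'(\mathbb Q_p)$, and let $\Gamma\subset G'(\mathbb Q)$ be an $\{\infty,p\}$-arithmetic lattice. Let $N\subset\mathsf G$ be generated by one-parameter unipotent subgroups. Let $\mu$ be an $N$-invariant ergodic probability measure on $\mathsf G/\Gamma$. Then there are a connected $\mathbb Q$-subgroup $F\subset G'$, a finite-index subgroup $F_1\subset F(\mathbb R)\times F(\mathbb Q_p)$, and $g\in\mathsf G$, such that $N\subset gF_1g^{-1}$ and $\mu$ is the $gF_1g^{-1}$-invariant measure on the closed orbit $gF_1\Gamma/\Gamma$.*

**Proposition 9.** *The measure $\nu$ is $G^+(\mathbb A)$-invariant.*

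*Proof.* **Step 1: a family of probability measures.** Let $Z(\mathbb A)^1$ be the norm-one subgroup. Put $\mathcal G=G'(\mathbb A)\times Z(\mathbb A)^1$ and $[G]=\mathcal G/G(\mathbb Q)$. This quotient has finite volume. The measure
$$\Theta=\int_{[G]}g\nu\otimes\operatorname{Dirac}_g\,dg$$
on $\mathcal X\times[G]$ is invariant under the diagonal action of $\mathcal G$. By Lemma 8(a), its projection to $\mathcal X$ is locally finite. Disintegrate $\Theta$ over $\mathcal X$ into probability measures $\mu_\xi$ on $[G]$.

By uniqueness of disintegration, $\mu_{g\xi}=g\mu_\xi$ almost everywhere, for each $g$. After a change on a null set, this holds for all $g$ and all $\xi$ in an invariant conull set [Zi, Proposition B.5]. So $\mu_\xi$ is invariant under the stabilizer of $\xi$ in $\mathcal G$.

Fix a typical $\xi=(x,t)$, and a prime $p$ as in Lemma 8(b). There are countably many pairs $(p,\mathfrak l)$ in Lemma 8(c). By Fubini's theorem we may assume that $g^{-1}\xi$ avoids all the corresponding null sets, for $\mu_\xi$-almost every $g$.

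**Step 2: the stabilizer of $\xi$.** We claim that every $h_p\in G_{x_p}^0(\mathbb Q_p)$ is the $p$-component of an element of $\mathcal G$ fixing $\xi$.

For $y\in X^\circ$, let $\chi_y:G_y^0\to Z\times\mathbb G_m$ be given by the projection to $Z$ and the determinant on the tangent space at $y$. The stabilizers are geometrically conjugate, so the image is a split subtorus $T_0$ independent of $y$. The group $\chi_{x_\infty}(G_{x_\infty}^0(\mathbb R))$ contains $T_0(\mathbb R)^0$. So there is $h_\infty\in G_{x_\infty}^0(\mathbb R)$ with
$$|\chi_{x_\infty}(h_\infty)|_\infty\,|\chi_{x_p}(h_p)|_p=1$$
in every coordinate. The adele $h=(h_\infty,h_p)$ lies in $\mathcal G$, fixes $x$, and has $c(h,x)=1$. This proves the claim.

**Step 3: rational hulls.** For $y\in X^\circ(\mathbb Q_p)$, let $\mathfrak n_y$ be the span of the nilpotent elements of $\mathfrak g'(\mathbb Q_p)\cap\operatorname{Lie}G_y$. Let $\mathfrak l_y\subset\mathfrak g'$ be the smallest $\mathbb Q$-subspace whose $\mathbb Q_p$-span contains $\mathfrak n_y$. The formula
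$$gG(\mathbb Q)\longmapsto\operatorname{Ad}(g_p)\big(\mathfrak l_{g_p^{-1}x_p}\otimes\mathbb Q_p\big)$$
gives a well-defined Borel map from $[G]$ to the Grassmannian of $\mathfrak g'(\mathbb Q_p)$. It is equivariant for the stabilizer of $\xi$. By Step 2, the image of $\mu_\xi$ is a $G_{x_p}^0(\mathbb Q_p)$-invariant probability measure.

Let $\varphi$ be a $\mathbb Q_p$-homomorphism from $\mathbb G_a$ or $\mathbb G_m$ to $G_{x_p}^0$. For every point $\mathfrak v$ of the Grassmannian, $\varphi(p^{-k})\mathfrak v$ converges to a $\varphi$-fixed point as $k\to\infty$. So an invariant probability measure is carried by the $\varphi$-fixed points. Since $G_{x_p}^0$ has a split maximal torus, finitely many such subgroups generate it as an algebraic group.

Consequently $G_y^0$ normalizes $\mathfrak l_y$, where $y=g_p^{-1}x_p$, for $\mu_\xi$-almost every $g$. By the choice of $\xi$, the subspace $\mathfrak l_y$ is an ideal. The group $G_y^0$ is generated by a torus and unipotent $\mathbb Q_p$-subgroups, so $\mathfrak n_y$ projects nontrivially to every non-toral factor. Hence
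$$\mathfrak l_{g_p^{-1}x_p}\supset\operatorname{Lie}G^+\quad\text{for $\mu_\xi$-almost every }g. \tag{8}$$

**Step 4: classification.** Let $N\subset G'(\mathbb Q_p)$ be generated by the one-parameter unipotent subgroups of $G_{x_p}(\mathbb Q_p)$. Almost every $N$-ergodic component $\mu$ of $\mu_\xi$ satisfies (8). It lies over a single point of $Z(\mathbb A)^1/Z(\mathbb Q)$, so we view it as a measure on $G'(\mathbb A)/G'(\mathbb Q)$.

Divide on the left by a compact open subgroup $K$ of the adelic points of $G'$ away from $\infty$ and $p$. By strong approximation the quotient is a space $\mathsf G/\Gamma$. Apply the classification to the image of $\mu$. Every $g'\in gF_1$ satisfies
$$\operatorname{Ad}(g'_p)^{-1}\mathfrak n_{x_p}\subset\operatorname{Lie}F\otimes\mathbb Q_p.$$
By (8), $F\supset G^+$. The group $G^+(\mathbb Q_p)$ is generated by its root subgroups, so it has no proper subgroup of finite index. It is therefore contained in $F_1$. As it is normal and $K$ is arbitrary, it preserves $\mu$, and hence $\mu_\xi$.

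Lift $\mu_\xi$ to a right $G(\mathbb Q)$-invariant measure on $\mathcal G$. For a unimodular direct factor of $\mathcal G$, left and right invariance are equivalent. So the lift is right invariant under $G^+(\mathbb Q_p)G^+(\mathbb Q)$, which is dense in $G^+(\mathbb A)$ by strong approximation. Thus $\mu_\xi$ is $G^+(\mathbb A)$-invariant.

It follows that $\Theta$ is invariant under $G^+(\mathbb A)$ acting on $[G]$ alone. For $\Phi\in C_c(\mathcal X)$, the continuous function $g\mapsto(g\nu)(\Phi)$ is therefore left $G^+(\mathbb A)$-invariant. Evaluate it at $g=1$. ∎

## 8. The toral factors

The projection of $G_x^0$ to a toral factor is a torus with a dense orbit on the flag variety of that factor. By dimension, the factor is $\mathrm{SL}_2$ and the torus is maximal.

The two fixed points of this torus on $\mathbb P^1$ define a $G$-equivariant map from $X^\circ$ to the unordered pairs of distinct points. The simple root $\alpha$ of the factor therefore has type T or N, and this map extends the pair $\{z_1,z_2\}$ of §2.2.

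In type T, the étale double cover that orders the pair is trivial over $X_\alpha$, and so it is trivial over $X^\circ$. Thus $z_1,z_2$ extend to $G$-equivariant maps $X^\circ\to\mathbb P^1$ that are nowhere equal. This has the following consequence.

$(\ast)$ *For a toral root $\alpha$ of type T, the colours $D^\pm$ are moved only by $\alpha$, and $\delta_\alpha$ has order zero along all other colours.*

Let $\alpha_1,\dots,\alpha_r$ be the roots of the toral factors, so that $U=(U\cap G^+)\times\mathbb G_a^r$. By Proposition 9, the function $u\mapsto u\nu$ on $[U]$ factors through $(\mathbb A/\mathbb Q)^r$. Let $\psi=\prod\psi_v$ be the standard character of $\mathbb A/\mathbb Q$. For $c\in\mathbb Q^r$ put
$$\nu_c=\int_{[U]}\psi\Big(\sum_jc_ju_j\Big)\,u\nu\,du.$$
Then $\nu_0=\mathfrak m$ and $|\nu_c|\le\mathfrak m$.

**Proposition 10.** *If $c\ne0$, then $\nu_c=0$.*

*Proof.* Since $|\nu_c|\le\mathfrak m$, it suffices to use the test functions $\Phi$ in (5). We enlarge $S$ so that the nonzero $c_j$ are $S$-units.

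**Case 1: $c_j\ne0$ for some root $\alpha=\alpha_j$ of type N.**

Let $T_x\subset\mathrm{SL}_2$ be the torus fixing $z_1(x)$ and $z_2(x)$. We claim that $T_x\subset G_x$. Indeed, $T_x$ centralizes $G_x^0$, and some element $h$ of $G_x$ inverts $T_x$. The group $N_G(G_x^0)/G_x^0$ is commutative, because $G_x^0$ is spherical [BP]. So $T_x=[h,T_x]\subset G_x^0$.

For $p\notin S$ and $b\in\mathbb F_p^\times$, put
$$E_b=\{x\in X_\alpha(\mathbb Z_p):z_1+z_2\in b/p+\mathbb Z_p\}.$$
These sets are disjoint and have measure $\asymp p^{-2}$. The function $H_p$ takes the same constant value on all of them.

For $x\in E_b$, Hensel's lemma shows that one of $z_1,z_2$ lies in $b/p+\mathbb Z_p$ and the other in $\mathbb Z_p$. Let $u\in\mathrm{SL}_2(\mathbb Q_p)$ be translation by $-b/p$. The points $uz_1,uz_2$ again have distinct reductions. So $(uz_1,uz_2)=(kz_1,kz_2)$ for some $k\in\mathrm{SL}_2(\mathbb Z_p)$. By the claim, $ux=kx\in X_\alpha(\mathbb Z_p)$. Hence $uE_b=E_{-b}$, and $u$ does not change $t$ over $E_b$.

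For any bounded compactly supported Borel function $\Phi'$ independent of $x_p$, it follows that
$$\nu_c(\Phi'1_{E_{-b}})=\psi_p(-c_jb/p)\,\nu_c(\Phi'1_{E_b}).$$
Let $f_p$ equal $\frac12(1+\psi_p(-c_jb/p))$ on each $E_b$, and $1$ elsewhere on $X(\mathbb Q_p)$. Then $\nu_c(\Phi')=\nu_c(\Phi'f_p)$. The mean of $|f_p|$ for $\tau_p$ is at most $1-\eta'/p$, with $\eta'>0$ fixed. Applying this at successive primes gives
$$|\nu_c(\Phi)|\le\mathfrak m(|\Phi|)\prod_{p\notin S,\ p\le y}(1-\eta'/p).$$
The right side tends to $0$ as $y\to\infty$.

**Case 2: $c_j\ne0$ only for roots of type T.**

We use the bound of Duke, Friedlander and Iwaniec [DFI, Theorems 1–3]. For every integer $k\ne0$ and every $\epsilon'>0$,
$$
\sum_{\substack{m\sim M,\ m'\sim M'\\(m,m')=1}}x_my_{m'}\,e^{2\pi ik\overline m/m'}
\ll_{\epsilon'}\|x\|_2\|y\|_2\,(|k|+MM')^{14/29}(M+M')^{1/58+\epsilon'}. \tag{9}
$$

Write $z_{j,1},z_{j,2},D_j^\pm$ for the data of $\alpha_j$. Unfold as in Proposition 6. Since $z_{j,1}(ux)=z_{j,1}(x)+u_j$, the integral over $X_a(\mathbb A)$ acquires the factor $\psi(\sum c_jz_{j,1}(x))$. Thus $\nu_c(\Phi)$ is the limit of $L^{1-\rho}$ times a sum of the form $\Sigma(W,1;1,L)$, with a new function $W$ and twisted densities $w_p^c$. These satisfy $|w_p^c|\le w_p$.

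By Lemma 2(b), the polar divisors of $z_{j,1}$ and $z_{j,2}$ are $D_j^+$ and $D_j^-$. So for $|e|\le1$ we have $w_p^c=w_p$, except that
$$w_p^c(\mathbf e_i,a)=\psi_p(c_j\delta_{\alpha_j}(a))\,w_p(\mathbf e_i,a)\quad\text{if }D_i=D_j^+.$$
Twist $w_p^0$ by the same factors. The new remainders satisfy the bound of Lemma 4. They are invariant under the kernel of $A(\mathbb Z_p)\to A(\mathbb Z/p^{|e|})$. Indeed $z_{j,1}(x)\in p^{-|e|}\mathbb Z_p$, so the corresponding congruence subgroup of $T(\mathbb Z_p)$ preserves the twist. Hence Step 1 of Proposition 5 applies, with the same modulus $q$.

Fix $j$ with $c_j\ne0$, and write $\pm$ for the indices of $D_j^\pm$. Insert a smooth cutoff $0\le\theta\le1$ that vanishes for $\min(\ell_+,\ell_-)\le\epsilon$ and equals $1$ for $\min(\ell_+,\ell_-)\ge2\epsilon$. By $|w_p^c|\le w_p$ and Proposition 5 applied to $1-\theta$, this changes the normalized sum by $O(\epsilon)+o(1)$.

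Now expand as in Step 1 of Proposition 5, with $|g|\le L^C$. Then $m_\pm\ge R^{\epsilon/2}$. Fix $g$, $s$ and all variables other than $m_\pm$. Restrict $m_\pm$ to classes modulo $q$ and to ranges $m_\pm\sim M_\pm$. By Lemma 2(b),
$$c_j\delta_{\alpha_j}(a)=\frac k{k'm_+m_-},$$
where $k\ne0$ and $k'\ge1$ are fixed integers. Here $k'\ll L^{C}$, and $k'$ is composed of primes dividing $q$. The support of $W$ gives $|k|\ll k'M_+M_-$.

The primes dividing $m_+$ contribute the phase
$$\exp\big(\pm2\pi i\,k\,\overline{k'm_-}/m_+\big).$$
By $(\ast)$, the phases of the other toral factors do not involve $m_\pm$. The quadratic symbols are multiplicative in $m_\pm$, and the condition $a\notin\mathcal T$ does not depend on their values.

After partial summation we can therefore apply (9), with $m=k'm_-$ and $m'=m_+$. It improves on the trivial bound by a factor
$$L^{O(1)}R^{\epsilon'}\min(M_+,M_-)^{-1/58}.$$
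For small $\epsilon'$ this is a negative power of $R$. The remaining summations cost only $L^{O(1)}$. Hence $\nu_c(\Phi)=O(\epsilon)$ for every $\epsilon>0$. ∎

**Proof of Theorem 1.** Let $\Phi\in C_c(\mathcal X)$. By Propositions 9 and 10, the continuous function $u\mapsto(u\nu)(\Phi)$ on $[U]$ is constant. By (7) its value is $\mathfrak m(\Phi)$. Taking $u=1$ gives $\nu=\mathfrak m$. This holds for every limit $\nu$, which proves (3) and the theorem. ∎
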